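\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}

\newcommand{\R}{\mathbb{R}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\dd}{\,\mathrm{d}}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}

\title{A pressure gap at infinity and ergodicity of geodesic flows\\ without bounds on the derivatives of the curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
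We prove that the geodesic flow of a complete manifold of finite volume and pinched negative curvature is ergodic and mixing for the Liouville measure, with no assumption on the derivatives of the curvature. The metric only has to be $C^2$. At infinity, the curvature may even tend to $0$ or, under an integrability condition, to $-\infty$.

We isolate the geodesics along which the curvature oscillates too fast for the classical distortion estimates, and show that their pressure is strictly smaller than the full pressure. Excursions outside compact sets distort the Liouville weights by subexponential factors only. The gap absorbs these factors and gives the Liouville measure a local product structure.
\end{abstract}

\section{Introduction}

On a smooth closed manifold of negative curvature, the geodesic flow is ergodic for the Liouville measure. This theorem of Hopf~\cite{Hopf} and Anosov~\cite{Anosov} rests on two facts. Time averages are constant along stable and unstable manifolds, and the Liouville measure has a \emph{local product structure}: connecting the past of a typical orbit to the future of another one produces an orbit which is still typical.

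The first fact is soft. The second one is classically deduced from the Hölder continuity of the unstable Jacobian, which requires control of the variations of the curvature. On a noncompact manifold of finite volume, this control is an additional assumption. Hopf already asked for a bounded gradient of the curvature, and the same bound is used in~\cite[Chap.~7]{PPS}. The criterion of Burns, Masur and Wilkinson~\cite{BMW}, based on the theory of Katok and Strelcyn~\cite{KS}, lets the curvature and its derivatives blow up, but at a controlled rate.

Without such an assumption the classical proof breaks down. Ballmann, Brin and Burns~\cite{BBB} built smooth surfaces of pinched negative curvature whose stable distribution is not Hölder continuous. In other settings, the loss of Hölder continuity has serious consequences: a $C^1$ Anosov diffeomorphism may have foliations which are not absolutely continuous~\cite{RY}, and a $C^1$ expanding map may preserve Lebesgue measure without being ergodic~\cite{Quas}. Whether pinching alone implies ergodicity has remained an open question, recently recorded by Dilsavor and Thompson~\cite{DT}. The preprints~\cite{LL,RRW} on ergodicity in nonpositive curvature address another obstacle, the vanishing of the curvature, and are not used here.

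We answer this question positively, under a hypothesis much weaker than pinching.

\medskip

\noindent{\bf Standing assumptions.} {\em $M$ is a connected manifold of dimension $n\ge 2$, with a complete Riemannian metric of class $C^2$, of finite volume and negative sectional curvature $K$. For some $r>0$,}
\begin{equation}\label{eq:hyp}
\int_M \sup_{B(x,r)}|K|^{1/2}\dd x<\infty .
\end{equation}

\begin{theo}\label{th:main}
The geodesic flow on $T^1M$ is ergodic and mixing for the Liouville measure.
\end{theo}

Condition~\eqref{eq:hyp} allows, for instance, ends isometric to $\mathrm{d}t^2+e^{-2t^2}\mathrm{d}\theta^2$ or to $\mathrm{d}t^2+t^{-4}\mathrm{d}\theta^2$. It is automatic when the curvature is bounded, which gives the following statement.

\begin{coro}\label{coro:main}
The Liouville measure is ergodic and mixing
\begin{enumerate}
\item on every complete connected manifold of finite volume with $-b^2\le K<0$, in particular under pinched negative curvature;
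\item for every negatively curved $C^2$ metric on a closed connected manifold.
\end{enumerate}
\end{coro}

In the second case the flow is only a $C^1$ Anosov flow, and to our knowledge this case is also new. We do not know whether~\eqref{eq:hyp} can be dropped, and we obtain no rate of mixing.

Theorem~\ref{th:main} follows from the product structure below. Let $X$ be the universal cover of $M$, let $m$ be the Liouville measure on $T^1X$, and let $\Lambda$ be the measure that it induces on the space of oriented geodesics.

\begin{theo}\label{th:product}
Every vector of $T^1X$ has a neighborhood $V$ with the following properties. For all $u,v\in V$, there is a unique geodesic $u\star v$ with the same negative endpoint as $u$ and the same positive endpoint as $v$. The image of the restriction of $m\otimes m$ to $V\times V$ under $(u,v)\mapsto u\star v$ is absolutely continuous with respect to $\Lambda$.
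\end{theo}

One step of the proof draws on the work of Gouëzel, Schapira and Tapie~\cite{GST} on \emph{pressure at infinity}, the weighted exponential growth rate of the trajectories which stay far from compact sets. We take one idea from them: exponential rates are estimated by separating the time spent in a compact set from the excursions outside of it~\cite[\S5.1]{GST}. Another step resembles their argument that a strict gap between the pressure at infinity and the full pressure survives subexponential errors, so that a measure known only up to such errors still ignores the escaping trajectories~\cite[\S7.3]{GST}. Their theorems assume bounded derivatives of the curvature and Hölder potentials, so none of them is applied here.

In our setting, the trajectories at infinity are the \emph{rough} geodesics, along which the curvature cannot be replaced by a Lipschitz approximation. We show in Theorem~\ref{th:gap} that they always have a pressure gap. The reason is that a fast oscillation of the curvature depends on the position only, so that most geodesics cross it transversally and average it out. This is the principle of the velocity averaging lemmas of kinetic theory~\cite{GLPS}, and of the smoothing property of the X-ray transform. We prove a version of it which involves no derivative of the curvature.

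The gap says that Liouville-typical geodesics are not rough. What we need is that the geodesics connecting the past of $u$ to the future of $v$ are not rough, before knowing that they are typical. The excursion argument breaks this circle: it bounds the density of their law by $e^{o(k)}$ at time $k$, and the gap absorbs this factor.

Section~\ref{sec:prelim} contains preliminaries. The gap is proved in Section~\ref{sec:gap}, and the subexponential bound in Section~\ref{sec:excursions}. These two sections can be read independently. They are combined in Section~\ref{sec:product} to prove Theorem~\ref{th:product}. Section~\ref{sec:hopf} deduces Theorem~\ref{th:main}, by the arguments of Hopf, Babillot~\cite{Bab} and Coudène~\cite{Cou}.

\section{Jacobi fields, Liouville measure}\label{sec:prelim}

\subsection{Geometric preliminaries}

We denote by $(g^t)$ the geodesic flow, by $v(t)\in X$ the base point of $g^tv$, and by $v^\pm\in\partial X$ the endpoints of $v\in T^1X$. The segment from $x$ to $y$ is $[x,y]$, and $P_{xy}$ is the parallel transport along it. Geodesics have unit speed. We endow $T^1X$ with the distance $\max_{|t|\le1}d(v(t),v'(t))$, and $T^1M$ with the quotient distance. Functions on $M$ are also viewed as functions on $X$, $T^1M$ and $T^1X$. The letter $C$ stands for positive constants which may change from line to line.

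For a $C^2$ metric, the geodesic flow is $C^1$, it preserves $m$, and its derivative is given by the Jacobi equation, whose coefficients are continuous. This follows from the smooth case by approximating the metric in the $C^2$ topology on compact sets. The usual consequences hold with the usual proofs. The space $X$ is CAT(0) and contains no flat strip, so two boundary points are joined by at most one geodesic. The map $\exp_x$ is a $C^1$ diffeomorphism, whose inverse $\log_x$ is $1$-Lipschitz.

The holonomy around a disc is bounded by the area times the curvature. Hence, if $|K|\le b^2$ on the union of the segments from $x$ to the points of $[y,y']$, then
\begin{equation}\label{eq:holonomy}
\|P_{y'x}P_{yy'}P_{xy}-\mathrm{Id}\|\le Cb^2\,d(y,y')\max\big(d(x,y),d(x,y')\big).
\end{equation}
We will also use the following classical fact~\cite[Lemma III.3.1]{Ballmann}, valid in a proper CAT(0) space for any geodesic which does not bound a flat strip.

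\begin{lemm}\label{lem:Ballmann}
Let $v\in T^1X$ and $\epsilon>0$. There are neighborhoods $N^\pm$ of $v^\pm$ in $X\cup\partial X$ such that every point of $N^-$ is joined to every point of $N^+$ by a geodesic, and every such geodesic passes at distance less than $\epsilon$ from $v(0)$.
\end{lemm}

After rescaling the metric, we may assume that~\eqref{eq:hyp} holds with $r=10$. Set
\[
\kappa(x)=1+\sup_{B(x,10)}|K|^{1/2},\qquad \lambda(x)=\min\Big(1,\inf_{B(x,10)}|K|\Big),
\]
where the supremum and the infimum run over all planes based in the ball. These functions are continuous, $\kappa$ is integrable on $M$, and $0<\lambda\le1$.

\subsection{The Riccati equation}

Let $\calR$ be the curvature tensor. If $T$ is an algebraic curvature tensor and $v$ is a unit vector, write $T[v]$ for the symmetric endomorphism $T(\cdot,v)v$ of $v^\perp$. Along a geodesic $\gamma$, we always identify the normal spaces by parallel transport. Endomorphisms are measured in the Hilbert--Schmidt norm.

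Put $A(t)=-\calR[\dot\gamma(t)]\ge0$. Let $Y_s$ solve $Y_s''=AY_s$ with $Y_s(s)=0$ and $Y_s'(s)=\mathrm{Id}$. For $t>s$, the endomorphism $U_s=Y_s'Y_s^{-1}$ is symmetric and solves $U'+U^2=A$. Define
\[
J(\gamma(s),\gamma(t))=\det Y_s(t),\qquad L=\log J .
\]
The function $J$ is symmetric, and $J(x,\cdot)$ is the density of the volume in polar coordinates centered at $x$. We recall the standard comparison results for the Riccati equation~\cite{EH}. For $s'\le s<t$,
\begin{equation}\label{eq:riccati}
\partial_tL(\gamma(s),\gamma(t))=\tr U_s(t),\qquad \frac1{t-s'}\le U_{s'}(t)\le U_s(t).
\end{equation}
If $A\le b^2$ on $[s,t]$, then
\begin{equation}\label{eq:upper}
U_s(t)\le b+\frac1{t-s},\qquad (t-s)^{n-1}\le J(\gamma(s),\gamma(t))\le\Big(\frac{\sinh b(t-s)}{b}\Big)^{n-1}.
\end{equation}
If $A\ge a$ on $[s,t]$ for a continuous function $a$ with values in $[0,1]$, then $U_{s'}\ge w$ on $(s,t]$, where $w'+w^2=a$ and $w(s)=0$. As $0\le w\le1$, we have
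\begin{equation}\label{eq:lower}
\int_{t_1}^{t_2}w\ge\int_{t_1}^{t_2}w^2\ge\int_{t_1}^{t_2}a-1\qquad (s\le t_1\le t_2\le t).
\end{equation}
Finally, if $U^i$ is a symmetric solution with coefficient $A_i$ for $i=1,2$, then $D=U^1-U^2$ satisfies
\begin{equation}\label{eq:difference}
D'=-WD-DW+A_1-A_2,\qquad\text{where } W=(U^1+U^2)/2 .
\end{equation}

\begin{lemm}[Contraction]\label{lem:contraction}
Let $c:[0,\ell]\to X$ be a geodesic segment with $\ell\ge2$. Let $c'$ be a geodesic with $c'(0)=c(0)$ which passes, in positive time, through a point $y'$ with $d(y',c(\ell))\le1$. Then, for $0\le t\le \ell-1$,
\[
d(c(t),c'(t))\le\min\Big\{1,\ \exp\Big(1-\int_t^{\ell-1}\lambda\circ c\Big)\Big\}.
\]
\end{lemm}

\begin{proof}
Let $(y_\theta)_{0\le\theta\le1}$ run through $[c(\ell),y']$ at constant speed, and let $c_\theta$ be the geodesic from $c(0)$ through $y_\theta$. The field $Z=\partial_\theta c_\theta$ is a normal Jacobi field vanishing at $0$, so its norm is nondecreasing. At time $d(c(0),y_\theta)\ge\ell-1$, it is the normal component of $\partial_\theta y_\theta$. Thus $|Z|\le1$ on $[0,\ell-1]$, and $d(c_\theta(t),c(t))\le1$ on this interval. We may therefore take $a=\lambda\circ c$ along $c_\theta$. Since $Z'=U_0Z$, we get $|Z|'\ge w|Z|$. Apply~\eqref{eq:lower} and integrate in $\theta$.
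\end{proof}

\begin{lemm}[Loss of memory]\label{lem:memory}
Let $s'\le s\le t-1$. Assume that $a\le A\le b^2$ on $[s,t+1]$, with $a$ as above and $b\ge1$. Then the quantity $L(\gamma(\sigma),\gamma(t+1))-L(\gamma(\sigma),\gamma(t))$ changes by at most $Cb\exp(-2\int_s^ta)$ when $\sigma=s'$ is replaced with $\sigma=s$.
\end{lemm}

\begin{proof}
The change is $\int_t^{t+1}\tr D$, where $D=U_s-U_{s'}$. We have $|D(s+1)|\le Cb$ by~\eqref{eq:riccati} and~\eqref{eq:upper}, and $|D|'\le-2w|D|$ by~\eqref{eq:difference}. We conclude with~\eqref{eq:lower}.
\end{proof}

The next lemma says that the Jacobian only depends on the primitive of the curvature.

\begin{lemm}[Stability]\label{lem:stability}
Let $b,\ell\ge1$, and let $A_1,A_2$ be continuous and symmetric on $[0,\ell]$, with $0\le A_i\le b^2$. Assume that $\Theta(t)=\int_0^t(A_1-A_2)$ satisfies $|\Theta|\le\delta$. Then the corresponding solutions $Y^1,Y^2$ starting at time $0$ satisfy
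\[
|\log\det Y^1(\ell)-\log\det Y^2(\ell)|\le C\delta b\ell^2 .
\]
\end{lemm}

\begin{proof}
Put $E=D-\Theta$. By~\eqref{eq:difference},
\[
E'=-WE-EW-(W\Theta+\Theta W),\qquad 1/t\le W\le b+1/t .
\]
Hence $(t^2|E|)'\le2\delta(bt^2+t)$. As $E$ is bounded near $0$, this gives $|D(t)|\le\delta(2+bt)$. The difference of the two logarithms tends to $0$ with $t$, and its derivative is $\tr D$.
\end{proof}

\subsection{Pressure of a family of geodesics}

Fix an arbitrary vector $v_0\in T^1X$ and set $o=v_0(0)$. Constants may now depend on $v_0$. Let $\calG$ be the space of oriented geodesics of $X$, each of them parametrized so that $\gamma(0)$ is its closest point to $o$. The map $(\gamma,t)\mapsto\dot\gamma(t)$ identifies $\calG\times\R$ with $T^1X$, and $m=\Lambda\otimes\mathrm{d}t$ for a Radon measure $\Lambda$. Polar coordinates give, for every Borel function $\varphi\ge0$,
\begin{equation}\label{eq:polar}
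\iint\varphi(x,z)e^{-L(x,z)}\dd x\dd z=\int_{T^1X}\int_0^\infty\varphi(v(0),v(t))\dd t\dd m(v)
=\int_{\calG}\iint_{s<t}\varphi(\gamma(s),\gamma(t))\dd s\dd t\dd\Lambda(\gamma).
\end{equation}

Let $\calG_o$ be the set of geodesics with $d(o,\gamma(0))\le1$, and let $\calS_k=\{x:k-1\le d(o,x)\le k+2\}$. For a Borel set $E\subset\calG_o$, let $Z_k(E)$ be the integral of $e^{-L(x,z)}\dd x\dd z$ over the pairs of points of $\calS_k$ such that the geodesic through $x$ and then $z$ belongs to $E$. This is the analogue of an annular sum in a Poincaré series, the potential being minus the unstable Jacobian. A geodesic of $\calG_o$ lies in $\calS_k$ when $k\le|t|\le k+1$, and only when $k-2\le|t|\le k+3$. So~\eqref{eq:polar} yields
\begin{equation}\label{eq:Z}
C^{-1}\Lambda(E)\le Z_k(E)\le C\Lambda(E).
\end{equation}

\begin{defi}
The \emph{pressure} of a sequence $\calA=(\calA_k)$ of Borel subsets of $\calG_o$ is
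\[
P(\calA)=\limsup_{k\to\infty}\frac1k\log Z_k(\calA_k).
\]
\end{defi}

By~\eqref{eq:Z}, the full pressure, obtained for $\calA_k=\calG_o$, is zero.

\section{Rough geodesics have negative pressure}\label{sec:gap}

\subsection{The pressure gap}

Fix $\beta>0$. For a large integer $k$, set
\[
\tau=e^{-\beta k},\qquad \rho=\tau^{3n+4}.
\]
We write $f\lesssim f'$ when $f\le Ck^Cf'$ for all large $k$.

Let $X_k$ be the closed $3$-neighborhood of $\{\kappa\le k\}$. We have $|K|\le k^2$ at distance less than $7$ from $X_k$, and all computations of this section take place in that region. There, by~\eqref{eq:upper},
\begin{equation}\label{eq:smallJ}
J(x,y)=t^{n-1}\big(1+O(k^2t^2)\big)\qquad\text{for } t=d(x,y)\le1/k .
\end{equation}
Let $\eta(x,y)=c_n\rho^{-n}\max(0,1-d(x,y)/\rho)$, where $c_n$ is chosen so that this kernel would have integral one in Euclidean space. For a tensor field $T$, set
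\[
T_\rho(x)=\int\eta(x,y)P_{yx}T(y)\dd y .
\]
We truncate the curvature and remove its local average:
\[
S=\mathbf 1_{X_k}\calR,\qquad h=S-S_\rho .
\]
These are fields of algebraic curvature tensors, invariant under the deck group. The field $h$ vanishes at distance more than $\rho$ from $X_k$, and $|h|\lesssim1$.

\begin{defi}
A geodesic $\gamma\in\calG_o$ is \emph{$k$-rough} if there is an interval $I\subset[-2k,2k]$ such that
\[
\Big|\int_Ih[\dot\gamma(t)]\dd t\Big|>\tau^{1/2}.
\]
\end{defi}

If the metric is $C^3$, then $h=O(\rho)$ above any fixed compact subset of $M$. For large $k$, a $k$-rough geodesic must then leave this subset during the time interval $[-2k,2k]$. In this sense, the pressure of rough geodesics is a pressure at infinity.

\begin{theo}\label{th:gap}
The sequence of the sets of $k$-rough geodesics has pressure at most $-\beta/2$.
\end{theo}

The theorem is a consequence of the following averaging estimate. For $v\in T^1X$, let
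\[
H(v)=\int_0^\tau h[g^tv]\dd t .
\]
The function $|H|$ descends to $T^1M$. The trivial bound is $|H|\lesssim\tau$, and we gain a factor $\tau$ on average.

\begin{prop}\label{prop:averaging}
We have $\|H\|_{L^2(T^1M)}\lesssim\tau^2$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{th:gap}]
The integrals of $h[\dot\gamma]$ and of $\tau^{-1}H(\dot\gamma)$ over an interval differ by at most $C\tau\sup|h|\lesssim\tau$. For large $k$, a $k$-rough geodesic therefore satisfies
\[
\int_{-2k}^{2k}|H(\dot\gamma(t))|\dd t\ge\tau^{3/2}/2 .
\]
The vectors $\dot\gamma(s)$, for $\gamma\in\calG_o$ and $0\le s\le1$, form a compact set $Q$, which projects to $T^1M$ with bounded multiplicity. As the Liouville measure of $T^1M$ is finite and invariant,
\[
\int_{\calG_o}\int_{-2k}^{2k}|H(\dot\gamma(t))|\dd t\dd\Lambda(\gamma)
\le\int_{-2k-1}^{2k}\int_Q|H(g^tv)|\dd m(v)\dd t\le Ck\|H\|_{L^2(T^1M)}\lesssim\tau^2 .
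\]
By Markov's inequality, the set of $k$-rough geodesics has $\Lambda$-measure $\lesssim\tau^{1/2}$. We conclude with~\eqref{eq:Z}.
\end{proof}

\subsection{Averaging the curvature along geodesics}

Say that a tensor field $T$ is \emph{$N$-Lipschitz} if $|T(y')-P_{yy'}T(y)|\le Nd(y,y')$ for all $y,y'$.

\begin{lemm}\label{lem:mollifier}
\begin{enumerate}
\item The field $S_\rho$ has a Lipschitz constant $\lesssim1/\rho$.
\item Let $\varphi$ be an $N$-Lipschitz field, bounded by $N$, and supported in a ball of radius $\tau$ whose center is within distance $1$ of $X_k$. Then $|\int\langle h,\varphi\rangle|\lesssim N\rho$.
\end{enumerate}
\end{lemm}

\begin{proof}
For the first assertion, as $|S_\rho|\lesssim1$, it suffices to consider points with $d(x,x')\le\rho$. The kernels $\eta(x,\cdot)$ and $\eta(x',\cdot)$ differ by at most $C\rho^{-n-1}d(x,x')$, and vanish outside a set of volume at most $C\rho^n$. By~\eqref{eq:holonomy}, the transports $P_{yx'}$ and $P_{xx'}P_{yx}$ differ by $\lesssim d(x,x')$.

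For the second assertion, the symmetry of $\eta$ gives $\int\langle h,\varphi\rangle=\int\langle S,\varphi-\varphi_\rho\rangle$. By~\eqref{eq:smallJ}, the integral of $\eta(y,\cdot)$ is $1+O(k^2\rho^2)$. Hence $|\varphi-\varphi_\rho|\lesssim N\rho$, and this field is supported in a ball of radius $2\tau$.
\end{proof}

The strategy for Proposition~\ref{prop:averaging} is to expand the square. Integrating over directions turns the correlation of $h$ along a geodesic into an integral of $h$ over a ball, against a kernel which contains the Jacobian $J$. We have no control on the regularity of $J$, but on a short time scale it can be replaced with its Euclidean value.

\begin{proof}[Proof of Proposition~\ref{prop:averaging}]
By invariance of the Liouville measure, $\|H\|_{L^2}^2=2\int_MI(x)\dd x$, where $I$ is the function, invariant under the deck group, defined on $X$ by
\[
I(x)=\int_{T^1_xX}\int_0^\tau(\tau-t)\,\big\langle h[v],h[g^tv]\big\rangle\dd t\dd v .
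\]
Since $M$ has finite volume, it suffices to show that $|I(x)|\lesssim\tau^4$ uniformly in $x$. We may assume that $h(x)\ne0$.

For $v\in T^1_xX$, let $\Xi(v)$ be the algebraic curvature tensor at $x$ such that
\[
\langle T,\Xi(v)\rangle=\big\langle h(x)[v],T[v]\big\rangle
\]
for every algebraic curvature tensor $T$ at $x$. It is a polynomial of degree four in $v$, with coefficients $\lesssim1$. Write $y=\exp_x(tv)$. In polar coordinates,
\[
I(x)=\int_{B(x,\tau)}\frac{\tau-t}{J(x,y)}\,\big\langle h(y),P_{xy}\Xi(v)\big\rangle\dd y .
\]
Put $r_0=\tau^3$ and
\[
\omega(t)=\max(\tau-t,0)\;t^{1-n}\min\big(1,(t/r_0)^n\big).
\]
By~\eqref{eq:smallJ}, the difference $|(\tau-t)-\omega(t)J(x,y)|$ is $\lesssim\tau t^2$ for $r_0\le t\le\tau$, and at most $C\tau$ for $t\le r_0$. Replacing $(\tau-t)/J$ with $\omega(t)$ thus creates an error $\lesssim\tau^4$:
\[
\Big|I(x)-\int\langle h,\varphi\rangle\Big|\lesssim\tau^4,\qquad\text{where }\varphi(y)=\omega(t)\,P_{xy}\Xi(v).
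\]
The functions $\omega(t)$, $|\omega'(t)|$ and $\omega(t)/t$ are bounded by $Cr_0^{-n}$. So the map $tv\mapsto\omega(t)\Xi(v)$ on $T_xX$ has supremum and Lipschitz constant $\lesssim r_0^{-n}$. As $\log_x$ is $1$-Lipschitz, \eqref{eq:holonomy} gives the same bounds for the field $\varphi$, which is supported in the ball of radius $\tau$ around $x$. Lemma~\ref{lem:mollifier} yields
\[
\Big|\int\langle h,\varphi\rangle\Big|\lesssim\rho\, r_0^{-n}=\tau^4 .\qedhere
\]
\end{proof}

\subsection{Jacobians along geodesics which are not rough}

Call a segment \emph{$k$-regular} if it is contained in $X_k$, has length between $1$ and $3k$, and is a subsegment of $\gamma([-2k,2k])$ for some $\gamma\in\calG_o$ which is not $k$-rough. The following proposition replaces the Hölder continuity of the unstable Jacobian.

\begin{prop}\label{prop:regular}
Let $[x,y]$ and $[x',y']$ be $k$-regular segments, with $d(x,x')\le\epsilon$ and $d(y,y')\le\epsilon$, where $\epsilon\le\rho$. Then
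\[
|L(x,y)-L(x',y')|\lesssim\tau^{1/2}+\epsilon/\rho .
\]
\end{prop}

\begin{proof}
Let $c,c'$ parametrize the two segments from $x$ and $x'$. Their lengths differ by at most $2\epsilon$. By~\eqref{eq:riccati} and~\eqref{eq:upper}, we may shorten the longer one at a cost $\lesssim\epsilon$, and assume that both are defined on $[0,\ell]$. By convexity, $d(c(t),c'(t))\le3\epsilon$ on this interval.

We claim that $|P_{xx'}\dot c(0)-\dot c'(0)|\lesssim\epsilon$. Indeed, with $z=c'(1)$, the vector $\dot c(0)=\log_xc(1)$ is within $3\epsilon$ of $\log_xz=-P_{zx}\log_zx$. Moreover, $\log_zx$ is within $\epsilon$ of $\log_zx'$, and $\dot c'(0)=-P_{zx'}\log_zx'$. The claim follows from~\eqref{eq:holonomy}.

We can thus choose parallel orthonormal frames $e(t)$ and $e'(t)$ along $c$ and $c'$, whose first vectors are the velocities, with $|P_{xx'}e(0)-e'(0)|\lesssim\epsilon$. Apply~\eqref{eq:holonomy} to the two triangles which make up the quadrilateral $c(0),c(t),c'(t),c'(0)$. We get $|P_{c(t)c'(t)}e(t)-e'(t)|\lesssim\epsilon$ for all $t$. By Lemma~\ref{lem:mollifier}, the matrices of $S_\rho[\dot c(t)]$ and $S_\rho[\dot c'(t)]$ in these frames differ by $\lesssim\epsilon/\rho$.

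On $X_k$ we have $\calR=S_\rho+h$, and the primitives of $h[\dot c]$ and $h[\dot c']$ are bounded by $\tau^{1/2}$. So the primitives of the two curvature matrices differ by $\lesssim\tau^{1/2}+\epsilon/\rho$. Lemma~\ref{lem:stability}, with $b=k$ and $\ell\le3k$, concludes the proof.
\end{proof}

\section{Excursions create only subexponential distortion}\label{sec:excursions}

\subsection{Connecting a past to a future}

By Lemma~\ref{lem:Ballmann}, there are an integer $k_0$ and a connected open neighborhood $V$ of $v_0$, contained in $T^1B(o,1/2)$, with the following property. For $u,v\in V$ and $s,t\ge k_0$, the segment $[u(-s),v(t)]$ meets $B(o,1/2)$, and so does a geodesic $u\star v$ going from $u^-$ to $v^+$.

Endow $\Omega=V\times V\times[0,1]^2$ with the finite measure $\bbP=m\otimes m\otimes\mathrm{d}\alpha\otimes\mathrm{d}\alpha'$. For $(u,v,\alpha,\alpha')\in\Omega$ and a large integer $k$, set
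\[
p=u(0),\qquad q=v(0),\qquad x_k=u(-k-\alpha),\qquad z_k=v(k+\alpha').
\]
Let $\gamma_u,\gamma_v\in\calG_o$ be the geodesics tangent to $u$ and $v$. Let $\gamma_k\in\calG_o$ be the geodesic through $x_k$ and then $z_k$. The point $\gamma_k(0)$ is within distance $1$ of $p$ and $q$. By convexity, $[x_k,z_k]$ lies in the $1$-neighborhood of $[x_k,p]\cup[q,z_k]$. Every limit of the sequence $(\gamma_k)$ therefore goes from $u^-$ to $v^+$, so that $\gamma_k\to u\star v$.

For $1\le r\le k+\alpha'$, let $y_k(r)$ be the point of $[x_k,z_k]$ at the same distance from $z_k$ as $v(r)$. Lemma~\ref{lem:contraction} gives
\begin{equation}\label{eq:shadow}
d\big(y_k(r),v(r)\big)\le\min\Big\{1,\ \exp\Big(2-\int_0^r\lambda(g^sv)\dd s\Big)\Big\}.
\end{equation}
The symmetric estimate holds along the past of $u$. These two descriptions cover $[x_k,z_k]$, except for a central piece of length at most $4$.

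For an integrable function $f$ on $T^1M$, denote by $\overline f$ the almost sure common limit of its forward and backward Birkhoff averages. As $\lambda$ is positive and $\kappa$ is integrable, almost every $v$ satisfies
\begin{equation}\label{eq:typical}
\overline\lambda(v)>0\qquad\text{and}\qquad\max_{|j|\le k}\kappa(g^jv)=o(k),
\end{equation}
where the maximum is over integers. Write $y_k(r)=\gamma_k(r+s_k)$, where $s_k\in[-1,1]$ does not depend on $r$, and pass to the limit in~\eqref{eq:shadow} along a subsequence. We obtain the following lemma.

\begin{lemm}\label{lem:asymptotic}
For almost every $(u,v)$, there are real numbers $s^-,s^+$ such that $\gamma=u\star v$ satisfies $d(\gamma(r+s^+),v(r))\to0$ as $r\to+\infty$, and $d(\gamma(r+s^-),u(r))\to0$ as $r\to-\infty$.
\end{lemm}

The law of $\gamma_k$ is governed by the \emph{distortion}
\[
\Delta_k=L(x_k,z_k)-L(x_k,p)-L(q,z_k).
\]

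\begin{lemm}\label{lem:transfer}
For every Borel set $E\subset\calG_o$, every $N\in\R$ and every large $k$,
\[
\bbP(\gamma_k\in E,\ \Delta_k\le N)\le Ce^N\Lambda(E),
\]
where $C$ and the threshold on $k$ do not depend on $E$ or $N$.
\end{lemm}

\begin{proof}
The pairs $(-u,k+\alpha)$ and $(v,k+\alpha')$ are the polar coordinates of $x_k$ and $z_k$, centered at $p$ and $q$. So the law of $(p,q,x_k,z_k)$ has density at most
\[
e^{-L(x_k,p)-L(q,z_k)}=e^{\Delta_k}e^{-L(x_k,z_k)}
\]
with respect to the volume of $X^4$. As $p,q\in B(o,1/2)$ and $x_k,z_k\in\calS_k$, the left-hand side of the lemma is at most $Ce^NZ_k(E)$. Apply~\eqref{eq:Z}.
\end{proof}

\subsection{Counting the time spent outside compact sets}

\begin{prop}\label{prop:subexp}
Almost surely, $\limsup_{k\to\infty}\Delta_k/k\le0$.
\end{prop}

Before proving this proposition, let us show how it combines with a pressure gap.

\begin{coro}\label{coro:avoid}
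If $P(\calA)<0$, then almost surely none of $\gamma_k$, $\gamma_u$, $\gamma_v$ belongs to $\calA_k$ when $k$ is large enough.
\end{coro}

\begin{proof}
Choose $\delta>0$ such that $\Lambda(\calA_k)\le e^{-2\delta k}$ for large $k$. The laws of $\gamma_u$ and $\gamma_v$ are bounded by $C\Lambda$, so the Borel--Cantelli lemma applies to them. By Lemma~\ref{lem:transfer}, the events $\{\gamma_k\in\calA_k,\ \Delta_k\le\delta k\}$ also have summable measures, so almost surely only finitely many of them occur. By Proposition~\ref{prop:subexp}, the condition $\Delta_k\le\delta k$ holds for all large $k$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:subexp}]
For an integer $\ell\ge1$ and a unit vector $\xi$, let $F_\ell(\xi)=\tr U_{-\ell}(0)$, computed along $t\mapsto\xi(t)$. These functions are continuous on $T^1M$. By~\eqref{eq:riccati}, they decrease to a function $F\ge0$. By~\eqref{eq:upper},
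\begin{equation}\label{eq:Fkappa}
F_\ell(\xi')\le C\kappa(\xi)\qquad\text{whenever } d(\xi(0),\xi'(0))\le1,
\end{equation}
with $C$ independent of $\ell$. Moreover, every segment $c:[0,T]\to X$ with $T\ge\ell$ satisf$\,\!$ies
\begin{equation}\label{eq:sandwich}
\int_1^TF(\dot c(t))\dd t\le L(c(0),c(T))\le L(c(0),c(\ell))+\int_\ell^TF_\ell(\dot c(t))\dd t .
\end{equation}

Fix $\ell$, a number $\delta>0$, and a compact set $\calK\subset T^1M$. We apply the upper bound in~\eqref{eq:sandwich} to $[x_k,z_k]$. The term coming from its first $\ell$ units of length is $o(k)$, by~\eqref{eq:upper} and~\eqref{eq:typical}. The central piece contributes $O(1)$. Let $\xi_k(r)$ be the tangent vector to $\gamma_k$ at $y_k(r)$, and distinguish two kinds of times.

Suppose first that $g^rv$ projects into $\calK$. By~\eqref{eq:shadow} and~\eqref{eq:typical}, the distances from $y_k(r-1)$ to $v(r-1)$ and from $y_k(r)$ to $v(r)$ tend to $0$ as $r\to\infty$, uniformly in $k$. A unit vector depends continuously on its positions at times $-1$ and $0$. By compactness of $\calK$, we get
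\[
F_\ell(\xi_k(r))\le F_\ell(g^rv)+\delta
\]
as soon as $r$ exceeds a threshold which does not depend on $k$.

During the excursions outside $\calK$, we only use~\eqref{eq:Fkappa}, which gives $F_\ell(\xi_k(r))\le C\kappa(g^rv)$.

The same two bounds hold along the past of $u$. Now apply the lower bound in~\eqref{eq:sandwich} to $[x_k,p]$ and to $[q,z_k]$, and subtract. By Birkhoff's theorem, almost surely,
\[
\limsup_{k\to\infty}\frac{\Delta_k}{k}\le\sum_{\xi\in\{u,v\}}\Big(\overline{(F_\ell-F)}(\xi)+C\,\overline{(\kappa\mathbf 1_{\calK^c})}(\xi)+\delta\Big).
\]
Let $\ell\to\infty$ and $\delta\to0$, and let $\calK$ exhaust $T^1M$, along sequences. The two Birkhoff averages decrease, and their integrals over $T^1M$ tend to $0$ by dominated convergence. So they tend to $0$ almost everywhere.
\end{proof}

\section{The pressure gap implies the product structure}\label{sec:product}

We now upgrade the subexponential bound of the previous section.

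\begin{prop}\label{prop:converges}
Almost surely, the sequence $(\Delta_k)$ converges.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{th:product}]
By Proposition~\ref{prop:converges}, the sets $\Omega_N=\{\sup_k\Delta_k\le N\}$ cover $\Omega$ up to a null set. Let $E\subset\calG$ be open. As $\gamma_k\to u\star v$, Fatou's lemma and Lemma~\ref{lem:transfer} give
\[
\bbP\big(\Omega_N\cap\{u\star v\in E\}\big)\le\liminf_{k\to\infty}\bbP\big(\Omega_N\cap\{\gamma_k\in E\}\big)\le Ce^N\Lambda(E).
\]
By outer regularity of $\Lambda$, the left-hand side is at most $Ce^N\Lambda(E)$ for every Borel set $E$. If $\Lambda(E)=0$, we get $u\star v\notin E$ almost surely. As $v_0$ was arbitrary, the theorem follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:converges}]
Fix $\chi>0$. By~\eqref{eq:typical}, it suffices to work on the set where $\overline\lambda(u)$ and $\overline\lambda(v)$ exceed $3\chi$. We use Section~\ref{sec:gap} with $\beta=\chi/(6n+8)$, and we put $\epsilon=e^{-\chi k}$, so that $\epsilon/\rho=e^{-\chi k/2}$.

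By Theorem~\ref{th:gap}, the sequence of the sets of geodesics which are $k$-rough or $(k-1)$-rough has negative pressure. By Corollary~\ref{coro:avoid}, almost surely and for all large $k$, none of $\gamma_k$, $\gamma_{k+1}$, $\gamma_u$, $\gamma_v$ is $k$-rough. Write
\[
x=x_k,\qquad z=z_k,\qquad x'=x_{k+1},\qquad z'=z_{k+1}.
\]
For large $k$, the segments $[x,z]$, $[x',z']$, $[x',p]$ and $[q,z']$ lie in $X_k$, by~\eqref{eq:typical}. All their subsegments of length at least $1$ are therefore $k$-regular.

Let $\bar x$ and $\bar z$ be the points of $[x',z']$ at distance $1$ from $x'$ and from $z'$. Let $y=v(k/2)$ and $\bar y=y_{k+1}(k/2)$. By~\eqref{eq:shadow} and its analogue for $u$, the distances $d(x,\bar x)$, $d(y,\bar y)$ and $d(z,\bar z)$ are at most $\epsilon$ for large $k$. We decompose $\Delta_{k+1}-\Delta_k=E_0+E_++E_-$, where
\begin{align*}
E_0&=L(\bar x,\bar z)-L(x,z),\\
E_+&=\big[L(x',z')-L(x',\bar z)\big]-\big[L(q,z')-L(q,z)\big],\\
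E_-&=\big[L(x',\bar z)-L(\bar x,\bar z)\big]-\big[L(x',p)-L(x,p)\big].
\end{align*}
Proposition~\ref{prop:regular} gives directly $|E_0|\lesssim\tau^{1/2}+\epsilon/\rho$.

To estimate $E_+$, note that the curvature is bounded above by $-\lambda(g^rv)$ both at $v(r)$ and at $y_{k+1}(r)$. By Lemma~\ref{lem:memory}, we may replace $x'$ with $\bar y$ in the first bracket, and $q$ with $y$ in the second one. For large $k$, the cost is at most
\[
Ck\exp\Big(-2\int_{k/2}^k\lambda(g^rv)\dd r\Big)\le\epsilon .
\]
Hence
\[
|E_+|\le\epsilon+|L(\bar y,z')-L(y,z')|+|L(\bar y,\bar z)-L(y,z)|\lesssim\tau^{1/2}+\epsilon/\rho,
\]
again by Proposition~\ref{prop:regular}. Since $L$ is symmetric, the term $E_-$ is handled in the same way after reversing the orientations, with $u(-k/2)$ in place of $y$.

We have shown that $|\Delta_{k+1}-\Delta_k|\lesssim e^{-\beta k/2}+e^{-\chi k/2}$ for all large $k$. This bound is summable.
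\end{proof}

\section{The product structure implies ergodicity and mixing}\label{sec:hopf}

We finally prove Theorem~\ref{th:main}, keeping the notation of Section~\ref{sec:excursions}.

\subsection{Ergodicity}

Let $f$ be continuous with compact support on $T^1M$. It is uniformly continuous. Let $f^+$ and $f^-$ be the upper limits of its forward and backward Birkhoff averages. They are constant along orbits, and they coincide on $\Lambda$-almost every geodesic. By Lemma~\ref{lem:asymptotic} and Theorem~\ref{th:product}, for almost every $(u,v)\in V\times V$,
\[
f^-(u)=f^-(u\star v)=f^+(u\star v)=f^+(v).
\]
By Fubini's theorem, $f^+$ is almost everywhere constant on $V$. As $v_0$ is arbitrary and $T^1X$ is connected, $f^+$ is almost everywhere constant. Such functions $f$ are dense in $L^2(T^1M)$, so the flow is ergodic.

\subsection{Mixing}

We follow the cross-ratio argument of Babillot~\cite{Bab}, and use the following result.

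\begin{theo}[Coudène~\cite{Cou}]\label{th:Coudene}
Let $T$ be an invertible measurable map of a metric space, preserving a finite Borel measure. Let $f\in L^2$, and let $\psi$ be a weak accumulation point of $(f\circ T^j)_{j\ge0}$. There is a set of full measure on which $\psi(\xi)=\psi(\xi')$ whenever $d(T^j\xi,T^j\xi')$ tends to $0$ as $j\to+\infty$ or as $j\to-\infty$.
\end{theo}

Let $f$ be a bounded measurable function on $T^1M$, and let $\psi$ be the weak limit of $f\circ g^{t_j}$ for some sequence $t_j\to+\infty$. By ergodicity and weak compactness, it suffices to show that $\psi$ is invariant under the flow. We may assume that the fractional parts of the $t_j$ converge to some $t_*$. Then Theorem~\ref{th:Coudene} applies to $\psi$, with $T=g^1$ and the function $f\circ g^{t_*}$. Write $\psi_u(r)=\psi(g^ru)$.

Let $b_v(y)=\lim_{t\to\infty}\big(d(y,v(t))-t\big)$ be the Busemann function of $v$. It is continuous in $(v,y)$, so that
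\[
\Sigma(u,v)=\min_{d(o,y)\le1}\big(b_{-u}(y)+b_v(y)\big)
\]
is continuous on $V\times V$. If $\gamma=u\star v$ and $s^\pm$ are as in Lemma~\ref{lem:asymptotic}, then
\[
b_{-u}(y)+b_v(y)=s^+-s^-+\lim_{t\to\infty}\big(d(y,\gamma(-t))+d(y,\gamma(t))-2t\big).
\]
The limit is nonnegative and vanishes on $\gamma$, so $\Sigma(u,v)=s^+-s^-$.

On $\Lambda$-almost every geodesic, almost every vector belongs to the set given by Theorem~\ref{th:Coudene}. By Theorem~\ref{th:product}, this holds for $\gamma_u$, $\gamma_v$ and $u\star v$, for almost every $(u,v)$. For almost every $r$, we then have
\[
\psi_u(r)=\psi\big(\dot\gamma(r+s^-)\big)=\psi_v\big(r-\Sigma(u,v)\big).
\]
Apply this identity to the four pairs formed from $u,u'$ and $v,v'$. For almost every $u\in V$ and almost every $(u',v,v')\in V^3$, the number
\[
\Sigma(u,v)-\Sigma(u',v)-\Sigma(u,v')+\Sigma(u',v')
\]
is a period of $\psi_u\in L^\infty(\R)$. The periods form a closed subgroup of $\R$. By continuity, this subgroup contains the above number for \emph{every} $(u',v,v')\in V^3$.

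This number vanishes when $u'=u$. Let us find a positive value. Choose $u'\ne u$ in $V$ with the same base point as $u$, and take $v=u$ and $v'=u'$. We have $\Sigma(u,u)=\Sigma(u',u')=0$. On the other hand, evaluating the Busemann functions at the midpoint of $[u(-1/2),u'(1/2)]$ gives
\[
\Sigma(u,u')\le d\big(u(-1/2),u'(1/2)\big)-1<0,
\]
and likewise $\Sigma(u',u)<0$.

As $V^3$ is connected, the group of periods contains a nontrivial interval, so it is $\R$. Thus $\psi_u$ is constant for almost every $u\in V$. Since $v_0$ is arbitrary, $\psi$ is invariant under the flow. This completes the proof of Theorem~\ref{th:main}. \qed

\end{document}
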